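\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KM}{\mathrm{K}}
\newcommand{\km}{\mathrm{k}}
\newcommand{\Ord}{\mathcal{X}}
\newcommand{\lau}[1]{(\!(#1)\!)}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\Tr}{Tr}

\title{The Kato--Kuzumaki conjecture over real closed fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

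\begin{document}

\begin{abstract}
We prove the Kato--Kuzumaki conjecture for nonreal function fields over real closed fields, and for iterated Laurent series fields over them. When such a field has orderings, we show that the predicted norm property holds for all Milnor $K$-classes with vanishing signatures. We give an application to sums of squares and close with some questions.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $F$ be a field of characteristic zero and write $\KM_q(F)$ for its $q$-th Milnor $K$-group. Every finite extension $L/F$ comes with a norm map $N_{L/F}\colon \KM_q(L)\to\KM_q(F)$. The \emph{$q$-th norm group} of an $F$-scheme $X$ of finite type is
\begin{equation}\label{eq:normgroup}
N_q(X/F)=\sum_{X(L)\neq\emptyset} N_{L/F}\bigl(\KM_q(L)\bigr)\subseteq \KM_q(F),
\end{equation}
where $L$ runs over finite extensions of $F$. For example, $N_0(X/F)=\Z$ exactly when $X$ has a zero-cycle of degree one.

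Following Kato and Kuzumaki \cite{KK86}, we say that $F$ is $C_i^q$ if $N_q(X/L)=\KM_q(L)$ for every finite extension $L/F$ and every hypersurface $X\subset\PP^n_L$ of degree $e$ with $e^i\le n$. They conjectured that $F$ is $C_i^q$ if and only if its cohomological dimension is at most $i+q$. For $i=0$ this follows from the norm residue isomorphism. The conjecture fails for certain fields built by transfinite induction \cite{Mer91,CTM04}, and the problem that remains is to decide it for the fields of arithmetic and geometry. Wittenberg proved $C_1^1$ for $p$-adic fields and totally imaginary number fields \cite{Wit15}. Izquierdo proved the whole conjecture for function fields over an algebraically closed field of characteristic zero \cite{Izq18}, and Gambardella and Kartas extended this to iterated Laurent series over such fields \cite{GK26}. Partial results for curves over local and higher local fields are obtained in \cite{ILA24,Gam25}.

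A field is \emph{nonreal} if it has no ordering. A nonreal function field in $d$ variables over a real closed field $R$, such as the function field of a variety without $R$-points, has cohomological dimension $d$. Lang conjectured that these fields are $C_d$ \cite{Lan53}. For $R=\RR$, after work of Witt and of Benoist on quadratic forms (see \cite{Ben19}), this was recently proved by Wu for $d=1$ \cite{Wu26} and by Beraldo for all $d$ \cite{Ber26}. Over $\RR$, the two extreme properties $C_d^0$ and $C_0^d$ are therefore known. To our knowledge, the properties $C_i^{d-i}$ with $0<i<d$ have been open for fields not containing $\sqrt{-1}$, beginning with $C_1^1$ for real surfaces without real points. In these cases Izquierdo's theorem shows only that $\KM_q(F)/N_q(X/F)$ is killed by $2$.

In this paper, $R$ is any real closed field, $F$ is an extension of $R$ of transcendence degree $d$, and $K=F\lau{t_1}\cdots\lau{t_m}$ with $m\geq 0$. We allow $K$ to have orderings, and we write $\KM_q(K)^+$ for the group of classes whose signature is zero at all of them. In Theorem \ref{thm:main}, we prove that
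\begin{equation}\label{eq:main}
\KM_q(K)^+\subseteq N_q(X/K)
\end{equation}
whenever $i+q\ge d+m$ and $X\subset\PP^n_K$ is defined by forms of degrees $e_1,\dots,e_s$ with $\sum e_j^i\le n$. If $K$ is nonreal, the left side is all of $\KM_q(K)$. We deduce in Theorem \ref{thm:KK} that for $F$ nonreal and finitely generated over $R$,
\[
K \text{ is } C_i^q \quad\Longleftrightarrow\quad i+q\ge d+m=\cd(K),
\]
which is the Kato--Kuzumaki conjecture for $K$. The case $q=1$ of (\ref{eq:main}) extends Pfister's theorem on sums of $2^d$ squares \cite{Pfi67} from one quadric to arbitrary hypersurfaces.

The proof starts from an idea of Izquierdo \cite{Izq18}: a symbol of length $q$ is defined over a subfield $E$ of transcendence degree $q$, and there it lies in top cohomological degree. Over an algebraically closed base, such a class is a norm from every finite extension of $E$. In our setting $E$ may have orderings even if $F$ has none, and then this is false. We replace it by a local-global principle for norms with respect to the orderings of $E$. We then show that at each ordering where this principle imposes a condition, the compositum of $F$ with the real closure of $E$ is nonreal. Beraldo's method, applied over that real closure, provides the required points.

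Section \ref{sec:prelim} collects what we need on Milnor $K$-theory, signatures and forms over nonreal fields. In Section \ref{sec:top}, we prove the local-global principle in top degree (Theorem \ref{thm:top}). In Section \ref{sec:main}, we prove (\ref{eq:main}), first for function fields and then for Laurent series, and deduce the conjecture. We also show there that the condition on signatures cannot be traded for the existence of real points on $X$. Section \ref{sec:open} contains some questions and the application to quadratic forms.

\section{Preliminaries}\label{sec:prelim}

All fields have characteristic zero, and all forms have positive degree.

\subsection{Milnor $K$-theory and cohomological dimension}\label{subsec:milnor}

We write $\km_q(E)=\KM_q(E)/2$. Norm maps are transitive and satisfy the projection formula. If $L/E$ is finite, $M/E$ is any extension and $L\otimes_E M=\prod_j L_j$, then
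\begin{equation}\label{eq:basechange}
\bigl(N_{L/E}\,\beta\bigr)_M=\sum_j N_{L_j/M}\bigl(\beta_{L_j}\bigr)
\end{equation}
for $\beta\in\KM_q(L)$ (see \cite[\S 7.3]{GS17}). By the projection formula, $N_*(X/E)$ is an ideal of $\KM_*(E)$. If $X$ is nonempty, this ideal contains the degree of a closed point, so it contains every divisible subgroup of $\KM_q(E)$.

By the theorem of Rost and Voevodsky \cite{Voe11}, there are isomorphisms
\[
\KM_q(E)/r\;\cong\; H^q\bigl(E,\mu_r^{\otimes q}\bigr)\qquad (r\geq 1),
\]
under which norms correspond to corestrictions. We denote the cohomological dimension of $E$ by $\cd(E)$ and put $\vcd(E)=\cd\bigl(E(\sqrt{-1})\bigr)$. The following consequence was foreseen in \cite{KK86}.

\begin{lemma}\label{lem:cd}
Suppose that $\cd(E)\le q$. Then $N_{L/E}\colon\KM_q(L)\to\KM_q(E)$ is surjective for every finite extension $L/E$, and $\KM_j(E)$ is divisible for $j>q$.
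\end{lemma}

\begin{proof}
The image of the norm contains $r\KM_q(E)$ for $r=[L:E]$. Modulo $r$ the norm is a corestriction, which is surjective in degree $q$ \cite[Chapter I, \S 3.3]{Ser97}. For $j>q$ we have $\KM_j(E)/r=0$ for all $r\ge1$.
\end{proof}

If $F$ has transcendence degree $d$ over a real closed field, then $\vcd(F)\le d$. If $F$ is moreover finitely generated, then $K=F\lau{t_1}\cdots\lau{t_m}$ has $\vcd(K)=d+m$ \cite[Chapter II, \S\S 4.2--4.3]{Ser97}. The absolute Galois group of a nonreal field is torsion-free, so $\cd$ and $\vcd$ agree for nonreal fields \cite{Ser65}.

\subsection{Orderings and signatures}\label{subsec:signatures}

Let $\Ord_E$ be the set of orderings of a field $E$. It is a profinite space for the topology generated by the sets $\{P: a>_P0\}$. We denote by $E_P$ a real closure of $E$ at $P$, and by $C(\Ord_E)$ the ring of continuous functions $\Ord_E\to\Z/2$.

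\begin{defn}
The \emph{signature} at $P\in\Ord_E$ is the ring homomorphism $\sgn_P\colon\KM_*(E)\to\Z/2$ that sends $\{a\}$ to $1$ if $a<_P0$ and to $0$ if $a>_P0$. We write $\KM_q(E)^+$ for the kernel of the resulting map $\sgn\colon\KM_q(E)\to C(\Ord_E)$.
\end{defn}

Thus $\KM_1(E)^+$ is the group of nonzero sums of squares, and $\KM_q(E)^+=\KM_q(E)$ if $E$ is nonreal. The next two lemmas are well known (cf.\ \cite{AEJ84}).

\begin{lemma}\label{lem:stone}
The signature induces an isomorphism from the direct limit of the groups $\km_j(E)$, taken along multiplication by $\{-1\}$, onto $C(\Ord_E)$.
\end{lemma}

\begin{proof}
The limit is the degree zero part $B$ of the ring $\km_*(E)[\{-1\}^{-1}]$. It is generated by the elements $\{a\}/\{-1\}$, and these are idempotent because $\{a,a\}=\{a,-1\}$. So $B$ is a Boolean ring. Its homomorphisms to $\Z/2$ correspond to the characters $\chi\colon E^\times\to\Z/2$ with $\chi(-1)=1$ and $\chi(c)\chi(1-c)=0$ for all $c\neq 0,1$. Every ordering gives such a character. Conversely, let $a,b\in\ker\chi$ and put $c=-b/a$. Then $\chi(c)=1$, so $c\ne1$ and $a+b=a(1-c)$ lies in $\ker\chi$. Hence $\ker\chi$ is the set of positive elements of an ordering. The lemma now follows from Stone's representation theorem.
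\end{proof}

\begin{lemma}\label{lem:trace}
Let $L/E$ be finite, $\beta\in\KM_q(L)$ and $P\in\Ord_E$. Then
\[
\sgn_P\bigl(N_{L/E}\,\beta\bigr)=\sum_{Q\mid P}\sgn_Q(\beta),
\]
where $Q$ runs over the finitely many orderings of $L$ extending $P$.
\end{lemma}

\begin{proof}
Apply (\ref{eq:basechange}) with $M=E_P$. The factors of $L\otimes_EE_P$ equal to $E_P$ correspond bijectively to the orderings $Q$. The other factors are algebraically closed. Norms from them are divisible by $2$, so they have signature zero.
\end{proof}

We use the following theorem of Orlov, Vishik and Voevodsky to find generators of $\KM_q(E)^+$.

\begin{thm}[{\cite[Theorem 3.3]{OVV07}}]\label{thm:OVV}
The annihilator in $\km_*(E)$ of a nonzero symbol is generated, as an ideal, by its elements of degree one.
\end{thm}

The corollary below is the analogue in $K$-theory of a result of Arason and Elman on torsion in the Witt ring \cite{AE01}.

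\begin{cor}\label{cor:generators}
For $q\ge1$, the group $\KM_q(E)^+$ is generated by the symbols $\{a_1,\dots,a_q\}$ with $a_1\in\KM_1(E)^+$.
\end{cor}

\begin{proof}
These symbols have signature zero, and there is nothing more to prove if $E$ is nonreal. Otherwise, let $\xi\in\KM_q(E)^+$. By Lemma \ref{lem:stone}, the class of $\xi$ in $\km_q(E)$ is killed by $\{-1\}^r$ for some $r\geq1$, and this symbol is nonzero in $\km_r(E)$. By Theorem \ref{thm:OVV}, we can write $\xi=\sum_j\{b_j\}\,\eta_j+2\eta$, where each $\{b_j\}$ is killed by $\{-1\}^r$ modulo $2$. Taking signatures shows that $b_j\in\KM_1(E)^+$. Finally, $2\eta$ is a sum of symbols whose first entry is a square.
\end{proof}

\subsection{Forms over nonreal fields}\label{subsec:forms}

\begin{defn}
A field is \emph{$C_i$ for systems} if any forms of degrees $e_1,\dots,e_s$ in more than $\sum_j e_j^i$ variables have a nontrivial common zero.
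\end{defn}

This property is expressed by a set of first-order sentences, and it implies the same property for every larger $i$. The next theorem is due to Beraldo for $R=\RR$ \cite[Theorem 1]{Ber26}. The extension to real closed fields is suggested at the end of that paper but not carried out. We need it for non-archimedean $R$ even to treat varieties over $\RR$, so we give Beraldo's argument in this generality.

\begin{thm}[Beraldo]\label{thm:lang}
A nonreal field $M$ of transcendence degree at most $i$ over a real closed field $R$ is $C_i$ for systems.
\end{thm}

\begin{proof}
Let $G_1,\dots,G_s$ be forms of degrees $e_1,\dots,e_s$ in $N>\sum e_j^i$ variables. We may assume that $M$ is finitely generated over $R$, of transcendence degree $r\le i$. Let $S=\bigoplus S_\mu$ be the homogeneous coordinate ring of an integral projective model of $M$. After clearing denominators, the $G_j$ have coefficients in some $S_a$, and there are nonzero elements $p_0,\dots,p_b$ of some $S_c$ with $\sum p_\nu^2=0$. The Hilbert polynomial of $S$ has degree $r$, so we can fix $\mu\geq c$ with
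\begin{equation}\label{eq:count}
N\dim S_{\mu-c}>\sum_j\dim S_{a+e_j\mu-c}.
\end{equation}
Choose positive definite inner products on the $R$-vector spaces $V=S_\mu^N$ and $S_{a+e_j\mu}$. The polynomial function $\Phi=\sum_j\|G_j\|^2$ attains a minimum on the unit sphere of $V$ \cite[Theorem 2.5.8]{BCR98}, say at $x$. We show that $\Phi(x)=0$.

By (\ref{eq:count}), there is a nonzero $v\in S_{\mu-c}^N$ with $\sum_l(\partial_lG_j)(x)\,v_l=0$ for all $j$. As polynomials in $\epsilon$, we then have
\[
G_j(x+\epsilon p_\nu v)\equiv G_j(x)+\epsilon^2p_\nu^2A_j \pmod{\epsilon^3},
\]
with $A_j\in S$ independent of $\nu$. Hence $\Phi(x+\epsilon p_\nu v)\equiv\Phi(x)+\gamma_\nu\epsilon^2$, where $\gamma_\nu=2\sum_j\langle G_j(x),p_\nu^2A_j\rangle$. Since $\sum\gamma_\nu=0$, some $\gamma_\nu$ is at most $0$. For this $\nu$ put $w=\pm p_\nu v$, with the sign chosen so that $\langle x,w\rangle\ge0$. Then $w\ne0$ because $S$ is a domain. For $\epsilon>0$, we have $\|x+\epsilon w\|^2\ge1+\epsilon^2\|w\|^2$. The homogeneity of the $G_j$ and the minimality of $\Phi(x)$ give
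\[
\Phi(x+\epsilon w)\ge\|x+\epsilon w\|^2\,\Phi(x)\ge\bigl(1+\epsilon^2\|w\|^2\bigr)\Phi(x).
\]
As this holds for all $\epsilon>0$ in $R$, we get $\|w\|^2\Phi(x)\le\gamma_\nu\le0$. So $G_j(x)=0$ for all $j$. Dividing $x$ by one of its nonzero coordinates gives a nontrivial common zero in $M^N$.
\end{proof}

The Ax--Kochen--Ershov theorem says that two henselian valued fields of residue characteristic zero are elementarily equivalent if their residue fields are and their value groups are \cite[\S 4.6]{PD11}. The idea of using it to transport $C_i$ properties is taken from Gambardella and Kartas \cite{GK26}.

\begin{prop}\label{prop:henselian}
Let $M$ be a henselian valued field whose residue field $\kappa$ is nonreal and has transcendence degree $c$ over a real closed field $R$. Suppose that the value group $\Gamma$ is a finite lexicographic product of copies of $\Z$ and $\Q$, with exactly $b$ copies of $\Z$. Then $M$ is $C_{b+c}$ for systems.
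\end{prop}

\begin{proof}
The Hahn series field $H=\kappa\lau{\Gamma}$ is henselian, with residue field $\kappa$ and value group $\Gamma$. Let $\Delta\subseteq\Gamma$ be the product of the copies of $\Q$. As $\Delta$ is divisible, the subfield $R'=R\lau{\Delta}$ of $H$ is real closed. Let $M_0\subseteq H$ be generated by $R'$, by $\kappa$, and by the $b$ monomials whose exponents generate the copies of $\Z$. Let $M_1$ be the algebraic closure of $M_0$ in $H$.

The field $M_1$ is nonreal and has transcendence degree at most $b+c$ over $R'$, so it is $C_{b+c}$ for systems by Theorem \ref{thm:lang}. It is henselian because it is algebraically closed in $H$. Its residue field is $\kappa$ and its value group is $\Gamma$, because the same is true of $M_0$ and of $H$. Therefore $M$ is elementarily equivalent to $M_1$.
\end{proof}

\section{Fields of virtual cohomological dimension $q$}\label{sec:top}

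In this section, $E$ is a field with $\vcd(E)\le q$, and $E'=E(\sqrt{-1})$. We show that the orderings of $E$ decide whether a class in $\KM_q(E)$ is a sum of norms from given extensions. We first treat the extension $E'$.

\begin{lemma}\label{lem:exact}
The sequence
\[
\KM_q(E')\xrightarrow{\;N_{E'/E}\;}\KM_q(E)\xrightarrow{\;\sgn\;}C(\Ord_E)\longrightarrow0
\]
is exact.
\end{lemma}

\begin{proof}
If $E'=E$, then $\Ord_E$ is empty and the statement is clear. Otherwise, the cohomology sequence of a quadratic extension \cite{Ara75} and the norm residue isomorphism give exact sequences
\[
\km_j(E')\xrightarrow{\;N_{E'/E}\;}\km_j(E)\xrightarrow{\;\{-1\}\;}\km_{j+1}(E)\longrightarrow\km_{j+1}(E').
\]
We have $\km_j(E')=0$ for $j>q$. So multiplication by $\{-1\}$ is surjective for $j=q$ and bijective for $j>q$. By Lemma \ref{lem:stone}, the signature identifies $\km_{q+1}(E)$ with $C(\Ord_E)$. This proves exactness modulo $2$, which suffices because the image of $N_{E'/E}$ contains $2\KM_q(E)$.
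\end{proof}

For $q=1$, the following theorem is a case of the Hasse principle for torsors under tori studied in \cite{CT96,Sch96}.

\begin{thm}\label{thm:top}
Let $E$ be a field with $\vcd(E)\le q$, and let $\mathcal{L}$ be a nonempty family of finite extensions of $E$. A class $\xi\in\KM_q(E)$ lies in
\[
N_{\mathcal{L}}=\sum_{L\in\mathcal{L}}N_{L/E}\bigl(\KM_q(L)\bigr)
\]
if and only if every ordering $P$ with $\sgn_P(\xi)\neq0$ extends to some $L\in\mathcal{L}$.
\end{thm}

\begin{proof}
The condition is necessary by Lemma \ref{lem:trace}. For the converse, we first show that $N_{\mathcal{L}}$ contains $\KM_q(E)^+$. Choose $L\in\mathcal{L}$ and put $L'=L(\sqrt{-1})$. Lemma \ref{lem:exact}, together with Lemma \ref{lem:cd} for $L'/E'$, gives
\[
\KM_q(E)^+=N_{E'/E}\bigl(\KM_q(E')\bigr)=N_{L'/E}\bigl(\KM_q(L')\bigr)\subseteq N_{L/E}\bigl(\KM_q(L)\bigr).
\]
It therefore suffices to show that $\sgn(\xi)$ lies in $I=\sgn(N_{\mathcal{L}})\subseteq C(\Ord_E)$.

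For $L\in\mathcal{L}$ and $g\in C(\Ord_L)$, define $(\Tr g)(P)=\sum_{Q\mid P}g(Q)$. Since $\vcd(L)\le q$, Lemma \ref{lem:exact} shows that $g$ is the signature of a class in $\KM_q(L)$. By Lemma \ref{lem:trace}, the function $\Tr g$ is then continuous, and $I$ is the subgroup generated by all such functions. For $h\in C(\Ord_E)$ we have $h\cdot\Tr g=\Tr(h_L\,g)$, where $h_L$ is the pullback of $h$ to $\Ord_L$. Hence $I$ is an ideal.

Let $P$ be an ordering with $\sgn_P(\xi)\ne0$, and choose $L\in\mathcal{L}$ to which it extends. As $\Ord_L$ is profinite, some $g\in C(\Ord_L)$ takes the value $1$ at exactly one of the finitely many extensions of $P$. Then $h_P=\Tr g$ lies in $I$ and satisfies $h_P(P)=1$. The support of $\sgn(\xi)$ is compact, so it is covered by the supports of finitely many of these functions, say $h_1,\dots,h_r$. Thus
\[
\sgn(\xi)=\sgn(\xi)\cdot\Bigl(1-\prod_{j=1}^r(1-h_j)\Bigr)\in I. \qedhere
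\]
\end{proof}

Taking for $\mathcal{L}$ the residue fields of the closed points of a scheme, we obtain a local-global principle for norm groups.

\begin{cor}\label{cor:hasse}
Suppose that $\vcd(E)\le q$, and let $X$ be a nonempty $E$-scheme of finite type. A class $\xi\in\KM_q(E)$ lies in $N_q(X/E)$ if and only if $X(E_P)\neq\emptyset$ for every ordering $P$ with $\sgn_P(\xi)\ne0$.
\end{cor}

\section{The main theorems}\label{sec:main}

We now apply Theorem \ref{thm:top} to subfields of $F$. We first obtain the inclusion (\ref{eq:main}) for function fields, and then for Laurent series. Throughout, $R$ is a real closed field and $F$ is an extension of $R$ of finite transcendence degree $d$. We say that a closed subscheme $X$ of $\PP^n$ is \emph{of type $i$} if it is defined by forms of degrees $e_1,\dots,e_s$ with $\sum e_j^i\le n$. Such a scheme is nonempty, and it has a point over every extension field that is $C_i$ for systems.

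\begin{defn}
Let $E$ be a field and $\eta\in\KM_a(E)$. The \emph{test fields} of $\eta$ are the algebraic closure $\overline{E}$ and the real closures $E_P$ with $\sgn_P(\eta)\neq0$.
\end{defn}

If $E$ is algebraically closed in an extension $M$, then $M\otimes_E\Omega$ is a field for every algebraic extension $\Omega/E$.

\begin{prop}\label{prop:criterion}
Let $M/E$ be a field extension such that $E$ is algebraically closed in $M$ and $\vcd(E)\le a$. Let $\eta\in\KM_a(E)$, and let $X$ be an $M$-scheme of finite type. If $X(M\otimes_E\Omega)\neq\emptyset$ for every test field $\Omega$ of $\eta$, then $\eta_M\in N_a(X/M)$.
\end{prop}

\begin{proof}
Let $\mathcal{L}$ be the family of finite extensions $L/E$ with $X(M\otimes_EL)\ne\emptyset$. Since $X$ is of finite type, every test field contains a member of $\mathcal{L}$. So $\mathcal{L}$ is nonempty, and every $P$ with $\sgn_P(\eta)\neq0$ extends to one of its members. By Theorem \ref{thm:top}, we have $\eta=\sum_jN_{L_j/E}(\beta_j)$ with $L_j\in\mathcal{L}$. By (\ref{eq:basechange}), the class $\eta_M$ is a sum of norms from the fields $M\otimes_EL_j$.
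\end{proof}

The next lemma is where the vanishing of the signatures is used.

\begin{lemma}\label{lem:subfield}
Let $0\le a\le d$. The group $\KM_a(F)^+$ is generated by classes $\eta_F$, with $\eta\in\KM_a(E)$ for a subfield $E\subseteq F$ depending on the generator, such that:
\begin{enumerate}
\item $E$ is algebraically closed in $F$, and $\vcd(E)\le a$;
\item for every test field $\Omega$ of $\eta$, the field $F\otimes_E\Omega$ is nonreal and has transcendence degree $d-a$ over a real closed subfield.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a\ge1$, Corollary \ref{cor:generators} shows that $\KM_a(F)^+$ is generated by symbols that it contains. For $a=0$, it is generated by an integer. In both cases, each generator is defined over an extension of $R$ inside $F$ of transcendence degree at most $a$. Enlarge this extension to one of transcendence degree exactly $a$, and let $E$ be its algebraic closure in $F$. The generator is then $\eta_F$ for some $\eta\in\KM_a(E)$, and (1) holds.

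For any test field $\Omega$, the field $F\otimes_E\Omega$ has transcendence degree $d-a$ over $\Omega$. If $\Omega=\overline{E}$, then (2) holds because an algebraically closed field of characteristic zero is a quadratic extension of a real closed field. Let $\Omega=E_P$ with $\sgn_P(\eta)\ne0$. An ordering of $F\otimes_EE_P$ would induce the unique ordering of $E_P$, so its restriction $Q$ to $F$ would extend $P$. Then $\sgn_Q(\eta_F)=\sgn_P(\eta)\neq0$, contrary to $\eta_F\in\KM_a(F)^+$. Hence $F\otimes_EE_P$ is nonreal.
\end{proof}

\begin{thm}\label{thm:functionfield}
Let $F$ have transcendence degree $d$ over a real closed field, and let $i,q\geq0$ satisfy $i+q\ge d$. If $X\subset\PP^n_F$ is of type $i$, then $\KM_q(F)^+\subseteq N_q(X/F)$.
\end{thm}

\begin{proof}
For $q\ge d$, this follows from Corollary \ref{cor:hasse}. Suppose that $q<d$, and let $\eta_F$ be one of the generators of Lemma \ref{lem:subfield}, with $a=q$. For every test field $\Omega$ of $\eta$, the field $F\otimes_E\Omega$ is $C_{d-q}$ for systems by Theorem \ref{thm:lang}. Since $d-q\le i$, the scheme $X$ has a point over this field. Proposition \ref{prop:criterion} gives $\eta_F\in N_q(X/F)$.
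\end{proof}

We turn to $K=F\lau{t_1}\cdots\lau{t_m}$. This field has a henselian valuation with residue field $F$ and value group $\Z^m$, ordered lexicographically. For a subset $J=\{j_1<\dots<j_b\}$ of $\{1,\dots,m\}$, we put $t_J=\{t_{j_1},\dots,t_{j_b}\}\in\KM_b(K)$, with $t_\emptyset=1$.

\begin{lemma}\label{lem:decompose}
Every $\xi\in\KM_q(K)$ can be written as
\[
\xi=\zeta+\sum_{|J|\le q}(\xi_J)_K\cdot t_J,
\]
where $\xi_J\in\KM_{q-|J|}(F)$ and $\zeta$ lies in a divisible subgroup of $\KM_q(K)$. If $\xi\in\KM_q(K)^+$, then $\xi_J\in\KM_{q-|J|}(F)^+$ for all $J$.
\end{lemma}

\begin{proof}
The group $K^\times$ is generated by $F^\times$, the $t_j$, and the group $U$ of units with residue $1$. By Hensel's lemma $U$ is divisible, so the symbols with an entry in $U$ generate a divisible subgroup. The decomposition follows from multilinearity, graded commutativity and the relations $\{t_j,t_j\}=\{-1,t_j\}$.

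For $P\in\Ord_F$ and $S\subseteq\{1,\dots,m\}$, there is an ordering $P_S$ of $K$ that extends $P$ and for which $t_j$ is negative exactly when $j\in S$. We have
\begin{equation}\label{eq:fan}
\sgn_{P_S}(\xi)=\sum_{J\subseteq S,\ |J|\le q}\sgn_P(\xi_J).
\end{equation}
If the left side vanishes for all $S$, then $\sgn_P(\xi_J)=0$ by induction on $|J|$.
\end{proof}

We can now prove our first main theorem.

\begin{thm}\label{thm:main}
Let $F$ have transcendence degree $d$ over a real closed field, and let $K=F\lau{t_1}\cdots\lau{t_m}$. Let $i,q\ge0$ satisfy $i+q\ge d+m$, and let $X\subset\PP^n_K$ be defined by forms of degrees $e_1,\dots,e_s$ with $\sum e_j^i\le n$. Then
\[
\KM_q(K)^+\subseteq N_q(X/K).
\]
\end{thm}

\begin{proof}
Recall that $N_q(X/K)$ contains every divisible subgroup of $\KM_q(K)$. By Lemma \ref{lem:decompose}, it suffices to show that it contains $\KM_a(F)^+\cdot t_J$ whenever $a+|J|=q$.

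If $a>d$, then $\KM_a(F)^+$ is a quotient of $\KM_a\bigl(F(\sqrt{-1})\bigr)$ by Lemma \ref{lem:exact}. It is therefore divisible by Lemma \ref{lem:cd}, and we are done. So assume that $a\le d$. Let $\eta_F$, with $\eta\in\KM_a(E)$, be one of the generators of Lemma \ref{lem:subfield}. We must show that $\eta_K\cdot t_J\in N_q(X/K)$.

\smallskip
\noindent\textbf{Step 1: A ramified extension from which $t_J$ is a norm.}
For $j\in J$, choose a compatible system of roots $s_{j,r}$ with $s_{j,r}^r=-t_j$. Put
\[
K_r=K(s_{j,r}:j\in J),\qquad K_\infty=\bigcup_{r\geq 1}K_r.
\]
The extension $K_r/K$ is totally ramified of degree $r^{|J|}$. If we adjoin the $s_{j,r}$ one at a time, then each has minimal polynomial $T^r+t_j$, so $-s_{j,r}$ has norm $t_j$ at that stage. Let $\sigma_r$ be the symbol with entries $-s_{j,r}$ for $j\in J$. The projection formula gives
\begin{equation}\label{eq:tJ}
N_{K_r/K}(\sigma_r)=t_J.
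\end{equation}

\noindent\textbf{Step 2: The class $\eta$ over $K_\infty$.}
The field $K_\infty$ is henselian with residue field $F$. Its value group is a lexicographic product of $|J|$ copies of $\Q$ and $m-|J|$ copies of $\Z$. The valuation is trivial on any algebraic extension of $F$ inside $K_\infty$, so such an extension embeds over $F$ in the residue field. Thus $F$, and hence also $E$, is algebraically closed in $K_\infty$.

Let $\Omega$ be a test field of $\eta$. Then
\[
K_\infty\otimes_E\Omega=K_\infty\otimes_F(F\otimes_E\Omega)
\]
is an unramified algebraic extension of $K_\infty$ with residue field $F\otimes_E\Omega$. By Lemma \ref{lem:subfield}, Proposition \ref{prop:henselian} applies to it with $c=d-a$ and $b=m-|J|$. Since
\[
b+c=d+m-q\le i,
\]
the scheme $X$ has a point over $K_\infty\otimes_E\Omega$. By Proposition \ref{prop:criterion}, we have $\eta_{K_\infty}\in N_a(X_{K_\infty}/K_\infty)$.

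\smallskip
\noindent\textbf{Step 3: Descent to $K$.}
An expression of $\eta_{K_\infty}$ as a sum of norms involves finitely many finite extensions, points of $X$ and symbols. These are all defined over some $K_r$. Milnor $K$-theory commutes with directed unions of fields, so by (\ref{eq:basechange}) the expression holds over $K_r$ once $r$ is sufficiently divisible. Thus $\eta_{K_r}\in N_a(X_{K_r}/K_r)$, and therefore $\eta_{K_r}\cdot\sigma_r\in N_q(X_{K_r}/K_r)$. By (\ref{eq:tJ}) and transitivity of norms,
\[
\eta_K\cdot t_J=N_{K_r/K}\bigl(\eta_{K_r}\cdot\sigma_r\bigr)\in N_q(X/K). \qedhere
\]
\end{proof}

Our second main theorem is the conjecture of Kato and Kuzumaki for these fields.

\begin{thm}\label{thm:KK}
Let $F$ be a nonreal field, finitely generated and of transcendence degree $d$ over a real closed field. Let $K=F\lau{t_1}\cdots\lau{t_m}$ with $m\ge0$, so that $\cd(K)=d+m$. For $i,q\ge0$, the field $K$ is $C_i^q$ if and only if $i+q\ge d+m$.
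\end{thm}

\begin{proof}
Suppose that $i+q\ge d+m$, and let $L/K$ be finite. A complete discretely valued field of residue characteristic zero is a Laurent series field over its residue field. By induction on $m$, the field $L$ is therefore isomorphic to $F'\lau{t_1}\cdots\lau{t_m}$ with $F'/F$ finite. As $L$ is nonreal, $\KM_q(L)^+=\KM_q(L)$. Theorem \ref{thm:main} now shows that $K$ is $C_i^q$.

The converse is a standard argument with Pfister forms. Suppose that $K$ is $C_i^q$, and let $u_0,\dots,u_{i+q}\in K^\times$. Let $X\subset\PP^{2^i}_K$ be the quadric of the form
\[
\bigl(\langle1,-u_1\rangle\otimes\dots\otimes\langle1,-u_i\rangle\bigr)\perp\langle-u_0\rangle.
\]
If $X(L)\neq\emptyset$, then the Pfister form $\bigotimes_{j=0}^i\langle1,-u_j\rangle$ is hyperbolic over $L$, so $\{u_0,\dots,u_i\}$ vanishes in $\km_{i+1}(L)$ \cite{EL72}. By the projection formula, $\{u_0,\dots,u_i\}$ kills $N_q(X/K)=\KM_q(K)$ modulo $2$. Thus $\{u_0,\dots,u_{i+q}\}$ vanishes modulo $2$, and $\km_{i+q+1}(K)=0$.

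On the other hand, a smooth closed point on a model of $F$ gives a valuation of $F$ with value group $\Z^d$, and hence a valuation $v$ of $K$ with value group $\Z^{d+m}$. The rule $\{a_1,\dots,a_j\}\mapsto v(a_1)\wedge\dots\wedge v(a_j)$ defines a surjection $\KM_j(K)\to\bigwedge^j\Z^{d+m}$. So $\km_j(K)\ne0$ for $j\le d+m$, and we conclude that $i+q\ge d+m$.
\end{proof}

When $K$ has orderings, the group $\KM_q(K)^+$ in Theorem \ref{thm:main} cannot be enlarged. Indeed, by Lemma \ref{lem:trace} the inclusion is an equality if $X$ has no point in any real closure of $K$. One could hope that $N_q(X/K)=\KM_q(K)$ when $X$ has points in all the real closures. This is true for $q\ge d+m$ by Corollary \ref{cor:hasse}. It fails for every smaller $q$, however many variables there are.

\begin{prop}\label{prop:failure}
Let $F$ be finitely generated of transcendence degree $d$ over a real closed field $R$, and suppose that $F$ has an ordering. Let $K=F\lau{t_1}\cdots\lau{t_m}$ and $0\le q<d+m$. For every $n\ge1$, there is a quartic hypersurface $X\subset\PP^n_K$ with points in all real closures of $K$ such that $N_q(X/K)\neq\KM_q(K)$.
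\end{prop}

\begin{proof}
By the Artin--Lang theorem, a smooth model of $F$ has an $R$-point. Expanding in local parameters there, we embed $K$ in $R\lau{u_1}\cdots\lau{u_{d+m}}$ in such a way that all the $u_j$ lie in $K$. Let $X$ be given by
\[
(y_1^2+\dots+y_n^2)^2=u_{q+1}^2\,y_0^4.
\]
It has a point in each real closure, where one of $\pm u_{q+1}$ is a square.

For $S\subseteq\{1,\dots,q+1\}$, consider the ordering of $R\lau{u_1}\cdots\lau{u_{d+m}}$ in which $u_j<0$ exactly when $j\in S$, and let $P_S$ be its restriction to $K$. Let $\beta\in\KM_q(K)$, and sum (\ref{eq:fan}), applied over $R\lau{u_1}\cdots\lau{u_{d+m}}$, over these sets $S$. Each $J$ with $|J|\le q$ occurs an even number of times, so the total is zero. We may therefore define
\[
\lambda(\beta)=\sum_{S\not\ni q+1}\sgn_{P_S}(\beta)=\sum_{S\ni q+1}\sgn_{P_S}(\beta).
\]
If $X(L)\ne\emptyset$, then either $L$ is nonreal or one of $\pm u_{q+1}$ is a sum of squares in $L$. In both cases, one of the two sums involves only orderings that do not extend to $L$. By Lemma \ref{lem:trace}, the homomorphism $\lambda$ vanishes on $N_q(X/K)$. But $\lambda(\{u_1,\dots,u_q\})=1$, where the empty symbol is $1\in\Z$.
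\end{proof}

\section{Open questions}\label{sec:open}

We first point out two situations that our method does not reach. We then explain what Theorem \ref{thm:main} says about quadratic forms.

\subsection{Other fields and other varieties}

In Theorem \ref{thm:main}, the Laurent variables are adjoined last. This is needed in Lemma \ref{lem:decompose}, and our proof does not cover function fields over $R\lau{t}$. The first case is the following.

\begin{ques}
Is every nonreal function field of a curve over $\RR\lau{t}$ a $C_1^1$ field?
\end{ques}

The proof of Theorem \ref{thm:functionfield} for $q=d-1$ uses only one property of $X$: it has a point over every nonreal extension of $F$ that has transcendence degree one over a real closed field. Wu \cite{Wu26} proves that smooth projective rationally connected varieties have points over nonreal function fields of curves over $\RR$. The same statement over all real closed fields would answer the next question positively.

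\begin{ques}
Let $F$ have transcendence degree $d\ge1$ over a real closed field, and let $X$ be a smooth projective rationally connected variety over $F$. Is $\KM_{d-1}(F)^+$ contained in $N_{d-1}(X/F)$?
\end{ques}

\subsection{Quadratic forms and sums of squares}

Let $K$ be as in Theorem \ref{thm:main}, and assume that $\delta=d+m\ge1$. For $q=1$, the theorem says that every nonzero sum of squares in $K$ is a product of norms from points of any hypersurface of degree $e$ in more than $e^{\delta-1}$ variables. For quadrics this takes the following form.

\begin{cor}\label{cor:spinor}
Let $\varphi$ be a nondegenerate quadratic form over $K$ of dimension greater than $2^{\delta-1}$. Every nonzero sum of squares in $K$ is a product of an even number of nonzero values of $\varphi$. In particular, if $K$ is nonreal, then the spinor norm $\mathrm{SO}(\varphi)(K)\to K^\times/K^{\times2}$ is surjective.
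\end{cor}

\begin{proof}
By Theorem \ref{thm:main}, it suffices to treat an element $N_{L/K}(x)$, where $\varphi_L$ is isotropic and $x\in L^\times$. The form $\varphi_L$ represents both $x$ and $1$. By Knebusch's norm principle \cite[Chapter VII, \S 5]{Lam05}, each of $N_{L/K}(x)$ and $N_{L/K}(1)$ is a product of $[L:K]$ nonzero values of $\varphi$. Multiplying the two expressions writes $N_{L/K}(x)$ as a product of $2[L:K]$ values.
\end{proof}

When $\varphi$ is the sum of $2^\delta$ squares, its nonzero values form a group, and the corollary gives back Pfister's bound \cite{Pfi67}. For a general $\varphi$, our proof gives no control on the number of factors.

\begin{ques}
Can the number of factors in Corollary \ref{cor:spinor} be bounded in terms of $\delta$ alone?
\end{ques}

\end{document}
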